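\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\X}{{\mathsf X}}
\newcommand{\Y}{{\mathsf Y}}
\newcommand{\E}{\mathop{\mathbf E}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\eps}{\epsilon}
\newcommand{\mult}{\mathrm{mult}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Cond}{\mathrm{Cond}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\pp}{{\mathfrak p}}
\newcommand{\calL}{{\mathcal L}}

\title{The Method of Multiplicities over Function Fields, with applications
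to Linear-Degree Extractors and List Recovery}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use the extended method of multiplicities to construct explicit extractors
whose seed length is optimal up to an additive constant. The following results
hold for any constant error.
\begin{enumerate}
\item For $n$-bit sources of any min-entropy $k$ above a constant, we give
strong extractors with seed length $\log n + O(1)$ and output length
$k/\log k$. This solves the problem of extracting $k^{\Omega(1)}$ bits with
such a seed for every $k$. Zuckerman's extractors of linear degree require
$k=\Omega(n)$.
\item For the same sources, we extract any constant fraction less than one of
the min-entropy with seed length $\log n+\log\log k+O(1)$.
\item We give explicit codes of constant rate, over an alphabet of size
$\ell^{O(1)}$, that are list-recoverable from lists of size $\ell$ with output
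list size $\ell^{O(\log\log \ell)}$. Here $\ell$ may be almost exponential in
the message length.
\end{enumerate}
The analysis follows a quantity that is stronger than min-entropy, namely the
size of the sets of outcomes on which low-degree polynomials can take arbitrary
values. For a random vector of algebraic functions, we show that if this
quantity is large at one place of the function field, then it is nearly as large
at most places. Counting zeroes with multiplicity makes the number of
exceptional places independent of the length of the vector, and this is what
allows a short seed.
\end{abstract}

\newpage

\section{Introduction}
\label{sec:intro}

This paper applies an algebraic technique of Dvir, Kopparty, Saraf and
Sudan~\cite{DKSS} to the problem of minimizing the seed of a randomness
extractor. In their {\em extended method of multiplicities}, a polynomial is made
to vanish to high order on a small set. Its derivatives are then used to show
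that it vanishes to high order on a larger set, and the argument ends with a
count of zeroes that takes their orders into account. This count remains useful
when the degree is far above the size of the field. In this way \cite{DKSS}
analyzed the curve merger of Dvir and Wigderson~\cite{DW} over a field whose size
does not depend on the length of the blocks, and reduced the entropy loss of
extractors with seed length $O(\log n)$.

The constant hidden in $O(\log n)$ is not studied in \cite{DKSS}. We show that
their technique can be used to bring the seed down to $\log n+O(1)$. We first
describe the results and the earlier work, and then the ideas in the proof.
Logarithms are to base $2$, and {\em explicit} means computable in deterministic
time polynomial in the input length $n$.

\subsection{Extractors of Linear Degree}

A $(k,\eps)$-extractor $\Ext:\bits^n\times\bits^d\to\bits^m$ turns any source of
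min-entropy $k$, together with a uniform $d$-bit seed, into $m$ bits that are
$\eps$-close to uniform. The number of seeds, $2^d$, is its {\em degree}. Many
applications enumerate the seeds. For example, to simulate a randomized algorithm
with a weak source, one runs it once for each seed and takes a majority vote.
The constant in front of $\log n$ in the seed length therefore becomes an exponent
in the running time.

Let $\eps$ be a constant. A random function extracts almost all of the
min-entropy with $d=\log n+O(1)$, and outside degenerate cases
$d\geq \log(n-k)-O(1)$ is necessary~\cite{NZ,RT}. So for $k\leq n/2$ the optimal
degree is linear in $n$. To match this explicitly is a long-standing problem.
Vadhan's monograph \cite[Chapter 6]{Vad} asks for explicit extractors with
$d=\log n+O(1)$ and output length $\Omega(k)$, or even just $k^{\Omega(1)}$.

The extractors of \cite{LRVW,GUV} work for every $k$ and output $\Omega(k)$
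bits, but their degree is a larger polynomial in $n$. Ta-Shma, Zuckerman and
Safra~\cite{TZS} reached seed length $\log n+O(\log\log n)$. They need $k$ to
be at least about $\sqrt n$, and for general $k$ they output about $k/\sqrt n$
bits. Shaltiel and Umans~\cite{SU} handled lower min-entropies with seed length
$(1+\gamma)\log n$, for any constant $\gamma>0$, and a sublinear output.
Zuckerman~\cite{Zuc} obtained linear degree and output length $\Omega(k)$ when
$k=\Omega(n)$. One may try to reduce to this last case with the algebraic
condensers and codes of \cite{GUV,GR}. These use fields of size $n^{\Omega(1)}$,
and their analyses give a constant entropy rate only at the cost of a further
factor $n^{\Omega(1)}$ in the degree.

We obtain linear degree for all min-entropies.

\begin{theorem}
\label{thm:linear}
For every $\eps>0$ there is a constant $C$ such that for all $C\leq k\leq n$
there is an explicit strong $(k,\eps)$-extractor with
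$$d\leq \log n+C \qquad\mbox{and}\qquad m\geq \frac{k}{\log k}.$$
\end{theorem}

With slightly more seed, the same construction extracts most of the min-entropy.

\begin{theorem}
\label{thm:most}
For every $\alpha,\eps>0$ there is a constant $C$ such that for all
$C\leq k\leq n$ there is an explicit strong $(k,\eps)$-extractor with
$$d\leq \log n+\log\log k+C \qquad\mbox{and}\qquad m\geq (1-\alpha)k.$$
\end{theorem}

Both statements are cases of a trade-off given in Theorem~\ref{thm:tradeoff}.
Theorem~\ref{thm:linear} settles the problem above in the form that asks for
$k^{\Omega(1)}$ bits. We do not settle the stronger form, which asks for
$\Omega(k)$ bits. We miss it by a factor of $\log k$, which can be put either in
the output length or in the degree. Also, we only treat constant error.

\subsection{Condensers and List-Recoverable Codes}

The new component of our extractors is a {\em condenser}, a seeded map that
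raises the entropy rate to a constant. Zuckerman's extractor uses $O(M)$ seeds on
a source of length $M$ and constant rate. To stay within $O(n)$ seeds in total,
the condenser may use only $O(n/M)$. Equivalently, its outputs for all seeds,
written one after another, must form a code of constant rate.

{\bf Informal Theorem [Condenser]:} {\em An $n$-bit source of min-entropy $k$
can be condensed explicitly to a source of length $M=\Theta(k/\log k)$ and
constant entropy rate, using $O(n/M)$ seeds.}

The formal statement is Theorem~\ref{thm:condenser}. In the language of codes it
gives the third result in the abstract (Theorem~\ref{thm:list}). By comparison,
the codes behind the condensers of \cite{GUV} have shorter output lists, of size
$\ell^{O(1)}$, but their rate tends to zero.

\subsection{Technique: Multiplicities and interpolation entropy}

Call a set in $\K^M$ {\em independent} if polynomials of degree at most $M$ can
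take arbitrary values on it. Say that a source has {\em interpolation entropy}
$a$ if it is a mixture of uniform distributions on independent sets of size at
least $2^a$. The proof has two parts.

The first part shows that interpolation entropy survives a change of field. We
view $\K$ as the residue field of a place of a function field, lift the $M$
coordinates to functions, and evaluate them at a random place $u$ of smaller
degree. Independence over $\K$ says that a certain determinant is a nonzero
function. If much of the interpolation entropy is lost at $u$, we can make most
columns of this determinant vanish to order $\Omega(M)$ on a small set of points.
By differentiating, we see that they vanish to the same order on a much larger
set. So the determinant has a zero of very high order at $u$. The factor
$\Omega(M)$ in this order cancels the factor $M$ in the degree of the determinant.
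As a result, $O(t)$ seeds suffice to pass from $\F_{q^t}$ to a field $\F_q$ of
constant size, however large $M$ is.

The second part turns min-entropy into interpolation entropy with no seed, and at
constant rate. We encode the input with a Reed-Solomon code over $\K$ and replace
the $j$th symbol by its $d_j$th root, where the $d_j$ are distinct primes. We show
that every large set of such words contains a large independent subset.

Several ingredients besides \cite{DKSS} come from earlier work. The encoding by
roots, and the argument with poles in Section~\ref{sec:create}, are adapted from
the variety-evasive sets of Dvir, Koll\'ar and Lovett~\cite{DKL}, which build on
\cite{DL}. Their exponents exceed the degree of the variety to be evaded, which
for us could be exponential. We use the observation that it is enough to exceed
the individual degrees of certain relations. Listing powers of a field element
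and evaluating their lifts is the idea of Parvaresh and Vardy~\cite{PV}. It was
used for condensers in \cite{GUV}, carried over to function fields by Guruswami
and Patthak~\cite{GP}, and recently applied there to linear sources by Cohen,
Doron and Goldgraber~\cite{CDG}. Comparing the degree of a determinant with its
local divisibility is the determinant method of Bombieri and Pila~\cite{BP} and
Heath-Brown~\cite{HB}. Simulating a large field on a curve with many points goes
back to Chudnovsky and Chudnovsky~\cite{CC}.

\paragraph{Organization of this paper.}
Section~\ref{sec:prelims} defines interpolation entropy and collects the facts we
need about function fields. Section~\ref{sec:special} contains the argument with
multiplicities, and Section~\ref{sec:field} uses it to reach a field of constant
size. Section~\ref{sec:create} analyzes the encoding by roots. The extractors are
assembled in Section~\ref{sec:extractor}, and the codes in
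Section~\ref{sec:list}.

\section{Preliminaries}
\label{sec:prelims}

We begin with multiplicities and independent sets, then define the entropy notion
used in the analysis, and end with background on function fields.

\subsection{Basic definitions}

Let $\K$ be a field and let $P\in\K[Y_1,\ldots,Y_M]$. For a vector $\mathbf i$ of
$M$ non-negative integers, the {\em Hasse derivative} $P^{(\mathbf i)}$ is defined
by the expansion
\begin{equation}
\label{eq:taylor}
P(\mathbf Y+\mathbf Z)=\sum_{\mathbf i}P^{(\mathbf i)}(\mathbf Y)\,\mathbf Z^{\mathbf i}.
\end{equation}
Its {\em order} is the sum of the entries of $\mathbf i$, and its degree is at
most that of $P$. We write $\mult(P,\mathbf y)\geq\mu$ if all derivatives of order
less than $\mu$ vanish at $\mathbf y$. This amounts to $\binom{M+\mu-1}{M}$
homogeneous linear conditions on $P$.

\begin{definition}[Rank and independence]
The {\em rank} of a finite set $S\subseteq\K^M$, denoted $\rk(S)$, is the dimension
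of the space of functions $S\to\K$ given by polynomials of total degree at most
$M$. The set $S$ is {\em independent} if $\rk(S)=|S|$.
\end{definition}

The degree bound is always the number of variables. The rank is one value of the
affine Hilbert function of $S$; see \cite{NW} for its use in combinatorial
geometry. It equals the rank of the matrix whose rows are indexed by the points of
$S$, whose columns are indexed by the monomials of degree at most $M$, and whose
entries are the evaluations. A subset of $S$ is independent exactly when its rows
are linearly independent. Hence every maximal independent subset of $S$ has
$\rk(S)$ elements.

\subsection{Properties of multiplicities}

The next lemma carries high multiplicity from the set on which we interpolate to
points outside it. As in \cite{DKSS}, the reason is that derivatives are again
polynomials of low degree.

\begin{lemma}
\label{lem:spread}
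Let $S_0$ be a maximal independent subset of a finite set $S\subseteq \K^M$, and
let $\deg P\leq M$. If $\mult(P,\mathbf y)\geq\mu$ for all $\mathbf y\in S_0$, then
$\mult(P,\mathbf y)\geq\mu$ for all $\mathbf y\in S$.
\end{lemma}
\begin{proof}
In the evaluation matrix, the rows of $S_0$ span the rows of $S$. So a polynomial
of degree at most $M$ that vanishes on $S_0$ vanishes on $S$. Apply this to each
derivative of $P$ of order less than $\mu$.
\end{proof}

\subsection{Interpolation entropy}

A random variable has {\em min-entropy} at least $k$ if it takes no value with
probability above $2^{-k}$. If it ranges over $\bits^n$, we call it an
{\em $(n,k)$-source}. For integer $k$, every such source is a convex combination
of uniform distributions on sets of size $2^k$.

\begin{definition}[Defect]
Let $\K$ be finite, let $\Y$ be a random variable on $\K^M$, and let $a$ be a real
number. The {\em defect} $\df_a(\Y)$ is the least $\eta\in[0,1]$ with the following
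property. The distribution of $\Y$ is a convex combination of distributions in
which components of total weight at least $1-\eta$ are uniform on independent sets
of size at least $2^a$. If $\df_a(\Y)=0$, we say that $\Y$ has
{\em interpolation entropy} at least $a$.
\end{definition}

Two properties follow directly from the definition. The defect of a convex
combination is at most the corresponding average of the defects. Also, apart from
a component of weight $\df_a(\Y)$, the variable $\Y$ has min-entropy at least $a$.
All our bounds on defects come from the next lemma.

\begin{lemma}
\label{lem:greedy}
Let $\X$ be uniform on a finite set $I$, let $\varphi:I\to\K^M$ be any map, and let
$a$ be real. Then there is a subset $I'\subseteq I$ with
$$\rk(\varphi(I'))<2^a \qquad\mbox{and}\qquad \df_a(\varphi(\X))\leq \frac{|I'|}{|I|}.$$
\end{lemma}
\begin{proof}
Start with $I'=I$. As long as $\rk(\varphi(I'))\geq 2^a$, take a maximal
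independent subset of $\varphi(I')$, choose one preimage in $I'$ for each of its
points, and remove these preimages from $I'$. Conditioned on $\X$ lying in any one
of the removed groups, $\varphi(\X)$ is uniform on an independent set of size at
least $2^a$.
\end{proof}

\subsection{Function fields}

Let $F$ be an algebraic function field in one variable, with full constant field
$\F_q$ and genus $g$. A place $u$ has a valuation $v_u$ and a residue field with
$q^{\deg u}$ elements. If $v_u(f)\geq 0$, we write $f(u)$ for the residue of $f$.
For an effective divisor $G$, the space $\calL(G)$ consists of the functions whose
poles are bounded by $G$. A product of at most $j$ elements of $\calL(G)$ lies in
$\calL(jG)$. The following facts can be found in \cite{Sti}. The second is a
consequence of the Riemann-Roch theorem, and the fourth is Corollary 5.2.10 there.

\begin{fact}
\label{fact:ff}
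Let $G$ be an effective divisor of $F$.
\begin{enumerate}
\item If $f\in\calL(G)$ is nonzero, then $\sum_u v_u(f)\deg u\leq\deg G$, where the
sum is over the zeroes of $f$.
\item If a place $\pp$ is outside the support of $G$ and
$\deg G\geq\deg\pp+2g-1$, then evaluation at $\pp$ maps $\calL(G)$ onto the residue
field of $\pp$.
\item If $u$ has residue field $\K'$, then the ring of functions with
$v_u(f)\geq0$ embeds in the power series ring $\K'[[\pi]]$. The series of $f$ has
constant term $f(u)$ and order $v_u(f)$.
\item If $2g+1\leq q^{(t-1)/2}(\sqrt q-1)$, then $F$ has a place of degree $t$.
\end{enumerate}
\end{fact}

We also need function fields with many places of degree one.

\begin{theorem}[Garcia and Stichtenoth \cite{GS}]
\label{thm:GS}
Let $q$ be an even power of a prime. Define $F_1=\F_q(x_1)$ and
$F_{e+1}=F_e(x_{e+1})$, where
$$x_{e+1}^{\sqrt q}+x_{e+1}=\frac{x_e^{\sqrt q}}{x_e^{\sqrt q-1}+1}.$$
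Then $F_e$ has full constant field $\F_q$, genus less than $q^{e/2}$, and more than
$(\sqrt q-1)q^{e/2}$ places of degree one.
\end{theorem}

\section{Specialization preserves interpolation entropy}
\label{sec:special}

Here we prove that interpolation entropy at one place of a function field forces
nearly as much at most other places. We measure the loss as follows. A map between
two fields is applied to vectors coordinate by coordinate.

\begin{definition}[Reduction]
A family of maps $\psi_u:\K\to\K'$, indexed by a finite set $U$, is a
{\em $(\lambda,\eta)$-reduction in dimension $M$} if for every random variable $\Y$
on $\K^M$ and every real $a$,
$$\E_{u\in U}\ \df_{a-\lambda}(\psi_u(\Y))\leq \df_a(\Y)+\eta .$$
\end{definition}

Applying the definition twice shows that the composition of a
$(\lambda_1,\eta_1)$-reduction and a $(\lambda_2,\eta_2)$-reduction, indexed by
pairs, is a $(\lambda_1+\lambda_2,\eta_1+\eta_2)$-reduction.

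Our reductions arise in the following way. Let $G$ be an effective divisor of $F$.
Let $\pp$ be a place outside its support, with residue field $\K$, such that
evaluation at $\pp$ maps $\calL(G)$ onto $\K$. Fix an $\F_q$-linear right inverse
$y\mapsto\hat y$ of this evaluation map. Let $U$ be a nonempty set of places of a
common degree $s$, all outside the support of $G$, and identify each of their
residue fields with $\K'=\F_{q^s}$. Define
\begin{equation}
\label{eq:psi}
\psi_u(y)=\hat y(u)\qquad (u\in U).
\end{equation}

\begin{theorem}[Specialization]
\label{thm:special}
For all integers $M,\mu\geq1$ and every real $\lambda$, the family \eqref{eq:psi}
is a $(\lambda,\eta)$-reduction in dimension $M$, where
$$\eta=\binom{M+\mu-1}{M}2^{-\lambda}+\frac{M}{\mu}\cdot\frac{\deg G}{s|U|}.$$
\end{theorem}

\begin{proof}
Write $B=\binom{M+\mu-1}{M}$. The defect is convex and never exceeds $1$. So it is
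enough to show that $\E_u\df_{a-\lambda}(\psi_u(\Y))\leq\eta$ when $\Y$ is uniform
on an independent set $S\subseteq\K^M$ of size $R\geq2^a$.

Since $S$ is independent, there are monomials $P_1,\ldots,P_R$ of degree at most
$M$ whose evaluation matrix on $S$ is invertible. Lift each $\mathbf y\in S$
coordinatewise to $\hat{\mathbf y}\in\calL(G)^M$, and let
$$\Delta=\det\big(P_i(\hat{\mathbf y})\big)_{\mathbf y\in S,\ 1\leq i\leq R}.$$
Then $\Delta\in\calL(RM\cdot G)$. Also $\Delta\neq0$, because $\Delta(\pp)\neq0$.

For each $u\in U$, Lemma~\ref{lem:greedy} gives a set $S_u\subseteq S$ with
\begin{equation}
\label{eq:Su}
\rk(\psi_u(S_u))<2^{a-\lambda}\leq 2^{-\lambda}R
\qquad\mbox{and}\qquad
\df_{a-\lambda}(\psi_u(\Y))\leq\frac{|S_u|}{R}.
\end{equation}
We show that a large set $S_u$ forces a zero of $\Delta$ of high order.

\begin{claim}
\label{clm:order}
For each $u\in U$,
$$v_u(\Delta)\geq\mu\left(|S_u|-B2^{-\lambda}R\right).$$
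\end{claim}
\begin{proof}
We compute in $\K'[[\pi]]$, using item 3 of Fact~\ref{fact:ff}. Let $V$ be the span
of $P_1,\ldots,P_R$ over $\K'$. Choose a maximal independent subset of
$\psi_u(S_u)$, and let $V_0$ be the space of polynomials in $V$ that have
multiplicity at least $\mu$ at each of its points. By \eqref{eq:Su}, the codimension
of $V_0$ in $V$ is at most $B2^{-\lambda}R$.

By Lemma~\ref{lem:spread}, every $P\in V_0$ has multiplicity at least $\mu$ at
$\psi_u(\mathbf y)$ for {\em all} $\mathbf y\in S_u$. Each coordinate of
$\hat{\mathbf y}-\psi_u(\mathbf y)$ is divisible by $\pi$. Expanding $P$ around
$\psi_u(\mathbf y)$ as in \eqref{eq:taylor}, we see that $\pi^\mu$ divides
$P(\hat{\mathbf y})$.

Now replace $P_1,\ldots,P_R$ by a basis of $V$ that contains a basis of $V_0$. This
multiplies $\Delta$ by a nonzero element of $\K'$. At most $B2^{-\lambda}R$ columns
of the new matrix come from polynomials outside $V_0$. Hence each term in the
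expansion of the determinant contains at least $|S_u|-B2^{-\lambda}R$ entries whose
row is in $S_u$ and whose column is in $V_0$. Each of these entries is divisible by
$\pi^\mu$.
\end{proof}

By the claim and item 1 of Fact~\ref{fact:ff},
$$s\mu\sum_{u\in U}\left(|S_u|-B2^{-\lambda}R\right)\leq RM\deg G .$$
Dividing by $s\mu R|U|$ gives $\E_u|S_u|/R\leq\eta$. Together with \eqref{eq:Su},
this proves the theorem.
\end{proof}

With $\mu=1$, the theorem is useful only when $|U|$ grows with $M$. Taking $\mu$ to
be a small multiple of $M$ removes this dependence.

\begin{corollary}
\label{cor:special}
For all $\delta,\eta\in(0,1)$ there is an integer $\Gamma=\Gamma(\delta,\eta)\geq2$
with the following property. If $s|U|\geq\Gamma\deg G$, then for every $M$ the
family \eqref{eq:psi} is a $(\delta M+\log(2/\eta),\,\eta)$-reduction in
dimension $M$.
\end{corollary}
\begin{proof}
Choose $\beta\in(0,1)$ so small that $\beta^{-\beta}(1-\beta)^{-1}\leq2^\delta$, and
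let $\Gamma=\lceil 2/(\beta\eta)\rceil$. Put $i=\lfloor\beta M\rfloor$ and
$\mu=i+1$. The binomial theorem gives $\binom{M+i}{M}\beta^i(1-\beta)^M\leq1$, so
$\binom{M+\mu-1}{M}\leq2^{\delta M}$. Also $M/\mu\leq1/\beta$. With
$\lambda=\delta M+\log(2/\eta)$, each of the two error terms in
Theorem~\ref{thm:special} is at most $\eta/2$.
\end{proof}

It matters below that $\Gamma$ does not depend on $q$.

\section{Reduction to a field of constant size}
\label{sec:field}

We now pass from $\F_{q^t}$ to $\F_q$ with $O(t)$ seeds. One application of
Corollary~\ref{cor:special} to the tower of Theorem~\ref{thm:GS} would achieve
this. However, it would require us to find a place of degree $t$ efficiently. To
avoid that, we first shrink the field twice using ordinary polynomials, after which
exhaustive search is affordable.

\begin{theorem}[Field reduction]
\label{thm:field}
Let $\delta,\eta\in(0,1)$, and let $q$ be a power of $4$ that is large enough in
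terms of $\delta$ and $\eta$. There is a constant $C_0$ such that for every
$t\geq1$ there is a family of maps $\psi_u:\F_{q^t}\to\F_q$, for $u\in U$, with the
following properties.
\begin{enumerate}
\item The size of $U$ is a power of two, and $|U|\leq C_0t$.
\item For every $M$, the family is a $(\delta M+C_0,\eta)$-reduction in
dimension $M$.
\item The map $y\mapsto(\psi_u(y))_{u\in U}$ is injective, and is computable in
time $t^{O(1)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Gamma=\Gamma(\delta/3,\eta/3)$, and assume that $\sqrt q\geq6\Gamma+1$. Call a
family of the form \eqref{eq:psi} {\em admissible} if $s|U|\geq\Gamma\deg G$ and
$|U|$ is a power of two. We construct two kinds of admissible families.

\begin{claim}
\label{clm:line}
For every $t\geq1$ there is an admissible family from $\F_{q^t}$ to $\F_{q^s}$ with
$s\leq2+\log t$ and $|U|\leq2\Gamma t/s$. It is computable in time $t^{O(1)}$.
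\end{claim}
\begin{proof}
Take $F=\F_q(T)$, and let $G$ be $t$ times the place at infinity. Let $\pp$ be given
by an irreducible polynomial of degree $t$, which can be found deterministically in
polynomial time~\cite{Sho}. The lift $\hat y$ is the polynomial of degree less than
$t$ that represents $y$.

Let $s$ be the least positive integer with $q^s\geq4\Gamma t$. Since
$q\geq4\Gamma$, we have $s\leq t$ and $s\leq2+\log t$. There are at least
$q^s/(2s)\geq2\Gamma t/s$ monic irreducible polynomials of degree $s$. As
$\Gamma t/s\geq1$, we can choose a set $U$ of them whose size is a power of two
between $\Gamma t/s$ and $2\Gamma t/s$. Since $q^s=O(t)$, we can find these
polynomials, and a root of each in a fixed copy of $\F_{q^s}$, by exhaustive search.
\end{proof}

\begin{claim}
\label{clm:tower}
For every $t\geq1$ there is an admissible family from $\F_{q^t}$ to $\F_q$ with
$|U|\leq6\Gamma\sqrt q\,t$. It is computable in time $2^{t^{O(1)}}$.
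\end{claim}
\begin{proof}
Let $e\geq1$ be least such that $N=q^{e/2}$ is at least $t$. Then
$N\leq\sqrt q\,t$. Take the field $F=F_e$ of Theorem~\ref{thm:GS}, whose genus $g$ is
less than $N$. If $e=1$, then $g=0$. If $e\geq2$, then $t>\sqrt q>8$, and so
$2g+1\leq2\sqrt q\,t\leq q^{(t-1)/2}$. In both cases item 4 of Fact~\ref{fact:ff}
gives a place $\pp$ of degree $t$.

Choose a place $u_0\neq\pp$ of degree one, and let $G=3N\cdot u_0$. Then
$\deg G\geq t+2g-1$, so evaluation at $\pp$ is onto by item 2 of
Fact~\ref{fact:ff}. Besides $u_0$, there are at least
$(\sqrt q-1)N\geq6\Gamma N$ places of degree one. Let $U$ be a set of them whose
size is a power of two between $3\Gamma N$ and $6\Gamma N$.

The field $F$ is given by explicit equations and has degree at most $t$ over
$\F_q(x_1)$. To find $\pp$, $u_0$ and $U$, we go through the $q^{O(t)}$ places of
$\F_q(x_1)$ of degree at most $t$ and list the places above each. This listing, a
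basis of $\calL(G)$, and the evaluations of that basis are provided by the standard
algorithms for function fields~\cite{Hes}, well within the stated time. The lift is
then found by linear algebra.
\end{proof}

Apply Claim~\ref{clm:line} twice and then Claim~\ref{clm:tower}, to get
$$\F_{q^t}\longrightarrow\F_{q^{t_1}}\longrightarrow\F_{q^{t_2}}\longrightarrow\F_q,
\qquad t_1\leq2+\log t,\quad t_2\leq2+\log t_1.$$
The two intermediate fields have $O(t)$ elements, so different representations of
them can be matched by exhaustive search. The size of the composed family is a power
of two, and is at most
$$\frac{2\Gamma t}{t_1}\cdot\frac{2\Gamma t_1}{t_2}\cdot6\Gamma\sqrt q\,t_2
=24\,\Gamma^3\sqrt q\,t .$$
By Corollary~\ref{cor:special}, it is a $(\delta M+3\log(6/\eta),\eta)$-reduction in
every dimension $M$. The running time is polynomial in $t$, because
$t_2=O(\log\log t)$ for large $t$. Finally, $s|U|>\deg G$ at each stage, so no
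nonzero element of $\calL(G)$ vanishes at all of $U$. Hence each stage is injective,
and so is the composition.
\end{proof}

\section{From min-entropy to interpolation entropy}
\label{sec:create}

A large set can have small rank, for example when it lies on a line. In this section
we describe a subset of $\K^w$ of constant rate in which this cannot happen. The
construction and its analysis follow \cite{DKL}, with smaller exponents.

Let $w,h\geq2$ and $1\leq r\leq w$ be integers, and let $\K$ be a finite field with
at least $w$ elements. Let $\mathcal C\subseteq\K^w$ be a Reed-Solomon code of
dimension $w-r+1$, and let $A$ be a parity-check matrix for it. Over every extension
of $\K$, the kernel of $A$ is again a Reed-Solomon code of this dimension. So each
nonzero vector in that kernel has at least $r$ nonzero entries. Let
$d_1,\ldots,d_w$ be distinct primes in the interval $(h,2h]$, and define
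$$\mathcal Z=\left\{\mathbf z\in\K^w:\ (z_1^{d_1},\ldots,z_w^{d_w})\in\mathcal C\right\}.$$

We use B\'ezout's inequality in the following standard form (see \cite{Hei}).

\begin{fact}
\label{fact:bezout}
If a collection of polynomials of degree at most $D$ in $w$ variables has finitely
many common zeroes over an algebraically closed field, then it has at most $D^w$
common zeroes.
\end{fact}

\begin{proposition}
\label{prop:evasive}
Let $S\subseteq\mathcal Z$ with $|S|>(wh)^w$. Then there is a set
$J\subseteq\{1,\ldots,w\}$ of size $r$ such that the monomials
$\prod_{j\in J}Z_j^{e_j}$, with $0\leq e_j<h$, are linearly independent as functions
on $S$.
\end{proposition}

\begin{proof}
Suppose there is no such $J$. Then for every $J$ of size $r$ there is a nonzero
polynomial $P_J$ in the variables $(Z_j)_{j\in J}$, of degree less than $h$ in each
of them, that vanishes on $S$. Let $W\subseteq\overline\K^{\,w}$ be the set of
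solutions, over the algebraic closure, of the equations
\begin{equation}
\label{eq:W}
A\cdot(Z_1^{d_1},\ldots,Z_w^{d_w})^{\top}=0,\qquad
P_J(\mathbf Z)=0\quad\mbox{for all $J$ of size $r$}.
\end{equation}
Then $S\subseteq W$, and all the equations have degree at most $wh$. By
Fact~\ref{fact:bezout}, the next claim gives $|S|\leq(wh)^w$, which is a
contradiction.

\begin{claim}
The set $W$ is finite.
\end{claim}
\begin{proof}
If $W$ is infinite, it contains an irreducible curve. The coordinates
$z_1,\ldots,z_w$ are elements of the function field of this curve over
$\overline\K$, and they satisfy \eqref{eq:W}. One of them is not constant, so it has
a pole at some place. Let $v$ be the valuation of that place, with $v(0)=\infty$, and
let $\pi$ satisfy $v(\pi)=1$. Put
$$\nu=\min_j\ d_j\,v(z_j)<0,\qquad J_0=\{j:\ d_j\,v(z_j)=\nu\}.$$
The vector $(\pi^{-\nu}z_j^{d_j})_j$ is in the kernel of $A$ and has no pole at this
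place. Its residue is a vector over $\overline\K$ in the kernel of $A$, whose support
is exactly $J_0$. Since $J_0$ is not empty, $|J_0|\geq r$.

Take $J\subseteq J_0$ of size $r$. The monomial $\prod_{j\in J}z_j^{e_j}$ has
valuation $\nu\sum_{j\in J}e_j/d_j$. Suppose that two exponent vectors $e$ and $e'$,
with entries in $\{0,\ldots,h-1\}$, give the same valuation. Then
$\sum_{j\in J}(e_j-e_j')/d_j=0$. Clearing denominators and reducing modulo the prime
$d_j$ shows that $d_j$ divides $e_j-e_j'$. Since $d_j>h$, we get $e=e'$.

So the nonzero terms of $P_J(\mathbf z)$ have distinct finite valuations, and their
sum cannot be zero. This contradicts \eqref{eq:W}.
\end{proof}

The proposition follows.
\end{proof}

The monomials in Proposition~\ref{prop:evasive} can have high degree. As in
\cite{PV,GUV}, we lower their degree by including repeated squares of the
coordinates. For an integer $1\leq c\leq\log h$, define
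$\Phi_c:\K^w\to\K^{cw}$ by
$$\Phi_c(\mathbf z)=\big(z_j^{2^i}\big)_{1\leq j\leq w,\ 0\leq i<c}.$$
For $c=1$ this is the identity map.

\begin{corollary}
\label{cor:create}
Let $k$ be a positive integer, and let $\mathsf Z$ be a random variable on
$\mathcal Z$ of min-entropy at least $k$. Then
$$\df_{cr}(\Phi_c(\mathsf Z))\leq(wh)^w\,2^{-k}.$$
\end{corollary}
\begin{proof}
By convexity, we may assume that $\mathsf Z$ is uniform on a set of size $2^k$. By
Lemma~\ref{lem:greedy}, it is enough to show that $\rk(\Phi_c(S))\geq2^{cr}$ whenever
$S\subseteq\mathcal Z$ and $|S|>(wh)^w$. Take $J$ from
Proposition~\ref{prop:evasive}. The $2^{cr}$ monomials $\prod_{j\in J}z_j^{e_j}$ with
$0\leq e_j<2^c$ are linearly independent on $S$. Writing each $e_j$ in binary
expresses such a monomial as a product of at most $cr\leq cw$ coordinates of
$\Phi_c(\mathbf z)$.
\end{proof}

\section{Extractors of linear degree}
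\label{sec:extractor}

We now combine the two previous sections into a condenser, and derive the extractors
from it.

\subsection{Definitions and Theorem Statement}

\begin{definition}[Strong extractor]
A map $\Ext:\bits^n\times\bits^d\to\bits^m$ is a {\em strong $(k,\eps)$-extractor} if
the following holds for every $(n,k)$-source $\X$. On average over the seeds
$y\in\bits^d$, the statistical distance of $\Ext(\X,y)$ from the uniform distribution
is at most $\eps$.
\end{definition}

Our main result is a trade-off between the degree and the output length.

\begin{theorem}
\label{thm:tradeoff}
For all $\alpha,\eps\in(0,1)$ there is a constant $C$ such that, for all integers
$C\leq k\leq n$ and $1\leq m\leq(1-\alpha)k$, there is an explicit strong
$(k,\eps)$-extractor $\Ext:\bits^n\times\bits^d\to\bits^m$ with
$$2^d\leq C\,n\left(1+\frac{m\log k}{k}\right).$$
\end{theorem}

Theorem~\ref{thm:linear} is the case $\alpha=1/2$ and $m=\lceil k/\log k\rceil$.
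Theorem~\ref{thm:most} follows by using $\alpha/2$ in place of $\alpha$ and taking
$m=\lceil(1-\alpha)k\rceil$. In both cases the condition on $m$ holds once $k$ is
large enough.

The proof uses the following condenser.

\begin{theorem}[Condenser]
\label{thm:condenser}
For every rational $\delta\in(0,1/8]$ and every $\eta\in(0,1)$, there are a power of
two $q$ and a constant $C_1$ such that the following holds. Let $C_1\leq k\leq n$ be
integers, and set
$$b=\left\lceil\frac{\log k}{\delta}\right\rceil,\qquad
w=\left\lfloor\frac{(1-2\delta)k}{b}\right\rfloor .$$
Let $1\leq c\leq b$ be an integer, and let $M=cw$. Then there is an explicit map
$\Cond:\bits^n\times U\to\F_q^M$, where $|U|\leq C_1n/w$ is a power of two, such that
every $(n,k)$-source $\X$ satisfies
$$\E_{u\in U}\ \df_{(1-3\delta)M}(\Cond(\X,u))\leq\eta .$$
Moreover, the map $x\mapsto(\Cond(x,u))_{u\in U}$ is injective.
\end{theorem}

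\subsection{Proof of Theorem~\ref{thm:condenser}}

Choose $q$ of the form $2^{2^i}$, large enough for Theorem~\ref{thm:field} with
parameters $\delta$ and $\eta/2$. Let $C_0$ be the constant given there. Throughout
the proof $k$, and therefore $w$, is large enough in terms of these constants. Set
$$h=2^b,\qquad r=\lceil(1-\delta)w\rceil,\qquad \K=\F_{q^t},$$
where $t$ is the least power of two that is at least $n/(\delta w)$. Then
$t\leq2n/(\delta w)$. We have $w\leq k\leq h^\delta$ and $h\leq2k^{1/\delta}$. Also
$t\geq k/w\geq b$, so $|\K|\geq h\geq w$. Thus the Reed-Solomon code $\mathcal C$ of
Section~\ref{sec:create} exists. Its dimension is $w-r+1\geq\delta w$, so it has at
least $2^n$ codewords.

Let $d_1,\ldots,d_w$ be distinct primes in $(h,2h]$, all congruent to $3$ modulo $4$.
They exist by the prime number theorem for arithmetic progressions, since $h$ is
large and $w\leq\sqrt h$. They can be found by trial division in time $k^{O(1)}$.

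No $d_j$ divides $|\K|-1$. To see this, note that $\log|\K|$ is a power of two. If
$d_j$ divided $|\K|-1$, then the order of $2$ modulo $d_j$ would be a power of two.
This order divides $d_j-1$, which is not divisible by $4$. So the order would be at
most $2$, which is impossible for $d_j>3$. Hence every element of $\K$ has a unique
$d_j$th root in $\K$. The root is computed in polynomial time, by raising to the
inverse of $d_j$ modulo $|\K|-1$.

\fbox{{\bf Step 1:} Encode $x\in\bits^n$ as $(y_1,\ldots,y_w)\in\mathcal C$. Compute
$\mathbf z(x)=(y_1^{1/d_1},\ldots,y_w^{1/d_w})$.}

This is an injective map into $\mathcal Z$, so $\mathbf z(\X)$ has min-entropy at
least $k$.

\fbox{{\bf Step 2:} Compute $\Phi_c(\mathbf z(x))\in\K^M$.}

By the choice of $w$,
$$(wh)^w\leq2^{(1+\delta)bw}\leq2^{(1+\delta)(1-2\delta)k}\leq2^{(1-\delta)k}.$$
So Corollary~\ref{cor:create} gives
$$\df_{cr}\big(\Phi_c(\mathbf z(\X))\big)\leq2^{-\delta k}\leq\eta/2 .$$
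Now let $\psi_u:\K\to\F_q$, for $u\in U$, be the family of Theorem~\ref{thm:field}.
Its size is at most $C_0t=O(n/w)$.

\fbox{{\bf Step 3:} Given the seed $u\in U$, output
$\Cond(x,u)=\psi_u\big(\Phi_c(\mathbf z(x))\big)$.}

The family is a $(\delta M+C_0,\eta/2)$-reduction in dimension $M$, so
$$\E_{u\in U}\ \df_{cr-\delta M-C_0}(\Cond(\X,u))\leq\eta .$$
We have $cr\geq(1-\delta)M$ and $C_0\leq\delta w\leq\delta M$. Hence
$cr-\delta M-C_0\geq(1-3\delta)M$. Lowering the subscript does not increase the
defect, so this is the required bound. All three steps take time polynomial in $n$.
Steps 1 and 2 are injective, and the last assertion follows from item 3 of
Theorem~\ref{thm:field}. \qed

\subsection{Proof of Theorem~\ref{thm:tradeoff}}

The output of the condenser has constant entropy rate, so we can finish with the
following result.

\begin{theorem}[Zuckerman \cite{Zuc}]
\label{thm:zuc}
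For all constants $\rho,\delta,\eps\in(0,1)$ and all large enough $N$, there is an
explicit strong $(\rho N,\eps)$-extractor on $\bits^N$ with $O(N)$ seeds and output
length at least $(1-\delta)\rho N$.
\end{theorem}

Fix a rational $\delta$ with $0<\delta\leq\alpha/8$, and let $\eta=\eps/2$. Take
$q$, $b$ and $w$ from Theorem~\ref{thm:condenser}, and apply that theorem with
$$c=\left\lceil\frac{mb}{(1-\alpha)k}\right\rceil .$$
Since $m\leq(1-\alpha)k$, we have $1\leq c\leq b$. Let $E_{\mathrm Z}$ be the
extractor of Theorem~\ref{thm:zuc} with $N=M\log q$, rate
$\rho=(1-3\delta)/\log q$, and error $\eps/2$. Its input length is large enough when
$k$ is, because $M\geq w$.

\fbox{{\bf Step 4:} Given a second seed $y$, output the first $m$ bits of
$E_{\mathrm Z}(\Cond(x,u),y)$.}

We check the error, the output length and the degree in turn.

For fixed $u$, the variable $\Cond(\X,u)$ has min-entropy at least
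$(1-3\delta)M=\rho N$, apart from a component whose weight is its defect. So on
average over $y$, the distance of the output from uniform is at most $\eps/2$ plus
this defect. Averaging over $u$ gives a total of at most $\eps$.

For large $k$ we have $bw\geq(1-3\delta)k$. The output length of $E_{\mathrm Z}$ is
therefore at least
$$(1-\delta)(1-3\delta)\,cw\ \geq\ (1-7\delta)\,\frac{ck}{b}
\ \geq\ (1-\alpha)\,\frac{ck}{b}\ \geq\ m .$$

Finally, the number of pairs $(u,y)$ is a power of two, and is at most
$$O(n/w)\cdot O(cw)=O(cn)=O\left(n\left(1+\frac{m\log k}{k}\right)\right).$$
This proves Theorem~\ref{thm:tradeoff}. \qed

The table below records what each step achieves, up to the stated errors.

\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
Map & Number of seeds & Range & Guarantee\\
\hline
$\mathbf z$ & $1$ & $\mathcal Z\subseteq\K^w$ & min-entropy $k$\\
$\Phi_c$ & $1$ & $\K^M$ & interpolation entropy $(1-\delta)M$\\
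$\psi_u$ & $O(n/w)$ & $\F_q^M$ & interpolation entropy $(1-3\delta)M$\\
$E_{\mathrm Z}$ & $O(M)$ & $\bits^m$ & uniform\\
\hline
\end{tabular}
\end{center}

\section{List-recoverable codes of constant rate}
\label{sec:list}

We close by stating the case $c=1$ of the condenser in terms of codes. The statement
is combinatorial: the encoding is efficient, but we do not give a recovery algorithm.

\begin{theorem}[List recovery]
\label{thm:list}
For every $\eps\in(0,1)$ there is a constant $C$ such that the following holds
whenever $\ell\geq C$ and $n\geq C\log\ell\cdot\log\log\ell$. There is an explicit
injective map $\Enc:\bits^n\to\Sigma^D$ with
$$|\Sigma|\leq\ell^{C}\qquad\mbox{and}\qquad D\log|\Sigma|\leq Cn .$$
For all sets $T_1,\ldots,T_D\subseteq\Sigma$ of size at most $\ell$, at most
$\ell^{C\log\log\ell}$ messages $x$ satisfy $\Enc(x)_u\in T_u$ for at least $\eps D$
indices $u$.
\end{theorem}

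\begin{proof}
Apply Theorem~\ref{thm:condenser} with $\delta=1/8$, $\eta=\eps/2$, $c=1$ and
$k=\lceil32\log\ell\cdot\log\log\ell\rceil$. Then $M=w=(3+o(1))\log\ell$ as
$\ell\to\infty$. Let $\Sigma=\F_q^w$, $D=|U|$ and
$\Enc(x)=(\Cond(x,u))_{u\in U}$. This map is injective, and the bounds on
$|\Sigma|$ and $D$ follow from $w=O(\log\ell)$ and $|U|\leq C_1n/w$.

Suppose that $2^k$ messages have the stated agreement, and let $\X$ be uniform on
them. For a uniform $u$, the event $\Cond(\X,u)\in T_u$ then has probability at least
$\eps$. On the other hand, Theorem~\ref{thm:condenser} bounds this probability by
$$\frac{\eps}{2}+\ell\cdot2^{-5w/8}=\frac{\eps}{2}+\ell^{-7/8+o(1)},$$
which is less than $\eps$ for large $\ell$. So there are fewer than
$2^k=\ell^{O(\log\log\ell)}$ such messages.
\end{proof}

\end{document}
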